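\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title{Few products, many $h$-fold sums:\\ the sharp exponent for every power saving}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Removing the dependence of $\epsilon$ on $h$ from a theorem of Bush and Croot, we show that for every fixed $0<\epsilon<1$, each finite $A\subseteq\mathbb{C}$ with $|A.A|\le |A|^{1+\epsilon}$ satisfies $|hA|\ge |A|^{(\kappa(\epsilon)-o(1))\log\log h}$ as $h\to\infty$. The constant $\kappa(\epsilon)>0$ is explicit and best possible. Even for real sets that are arbitrarily large in terms of $h$, it cannot be improved by more than a factor of $2$.
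\end{abstract}

\section{Introduction}
Let $A$ be a finite nonempty set of complex numbers, and write
\[ A.A:=\{aa':a,a'\in A\},\qquad hA:=\{a_1+\dots+a_h:a_i\in A\}. \]
For $\lambda>0$ put $g(\lambda):=(1+\lambda)\log(1+\lambda)-\lambda\log\lambda$. Given $0<\epsilon<1$, define
\[ \kappa(\epsilon):=\frac{\lambda}{g(\lambda)},\qquad\text{where $\lambda$ is the unique solution of } g(2\lambda)=(1+\epsilon)g(\lambda). \]
Our main result says that any power saving in the product set forces unbounded growth of the sumsets.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following holds for every integer $h\ge C$ and every $0<\epsilon<1$. If $A\subseteq\mathbb{C}$ and $|A.A|\le|A|^{1+\epsilon}$, then
\[ |hA|\ge |A|^{\kappa(\epsilon)\,(\log\log h-C\log\log\log h-C/\epsilon)}. \]
\end{theorem}

No lower bound on $|A|$ is required. The set $\{1,\dots,N\}$ shows that $\epsilon=1$ must be excluded. The main term is optimal for every $\epsilon$.

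\begin{theorem}\label{sharp}
Fix $0<\epsilon<1$ and $\eta>0$, and let $h$ be sufficiently large.
\begin{enumerate}
\item There is $A\subseteq\mathbb{Z}$ with $|A|\ge2$, $|A.A|\le|A|^{1+\epsilon}$ and $|hA|\le|A|^{(\kappa(\epsilon)+\eta)\log\log h}$.
\item There are arbitrarily large $A\subseteq\mathbb{R}$ with $|A.A|\le|A|^{1+\epsilon}$ and $|hA|\le|A|^{(2\kappa(\epsilon)+\eta)\log\log h}$.
\end{enumerate}
\end{theorem}

Thus the infimum of $\log|hA|/\log|A|$, over sets with $|A|\ge 2$ and $|A.A|\le|A|^{1+\epsilon}$, is asymptotic to $\kappa(\epsilon)\log\log h$ in each of $\mathbb{Z}$, $\mathbb{R}$ and $\mathbb{C}$. The sets in the first part have size polynomial in $h$. If one first lets $|A|\to\infty$ in $\mathbb{R}$ or $\mathbb{C}$, we determine the constant only up to the factor $2$. At the two ends of the range,
\begin{equation}\label{ends}
\kappa(\epsilon)\sim\frac{\epsilon\,2^{1/\epsilon}}{e\log 2}\quad(\epsilon\to0),\qquad \kappa(\epsilon)\sim\frac{1-\epsilon}{\log4}\quad(\epsilon\to1).
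\end{equation}
The second end corresponds to an inequality with no hypothesis on $A$.

\begin{theorem}\label{endpoint}
As $h\to\infty$, uniformly over finite nonempty $A\subseteq\mathbb{C}$,
\[ |A.A|\ge |A|^2\,|hA|^{-(\log4+o(1))/\log\log h}. \]
The constant $\log 4$ cannot be lowered.
\end{theorem}

\subsection{Background}
Erd\H{o}s and Szemer\'edi \cite{ES} conjectured that a set of integers has either $|A|^{h-o(1)}$ sums or $|A|^{h-o(1)}$ products of $h$ elements. Over the reals the conjecture was recently disproved by Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}. The case in which the product set is very small has a separate history. For integers, Chang \cite{Chang} treated $|A.A|\ll|A|$, and Bourgain and Chang \cite{BC} allowed a small power of $|A|$. The following bound is due to Zhelezov and P\'alv\"olgyi.

\begin{theorem}[\cite{ZP}]\label{zp}
Let $0<\delta<1$. If $A\subseteq\mathbb{Z}$ and $|A.A|=K|A|$, then
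\[ |hA|\gg_h|A|^{h-2\delta h\log_2h}K^{-2h/\delta}. \]
\end{theorem}

For real sets with $|A.A|\le|A|^{1+\epsilon}$ and $\epsilon$ small in terms of $h$, Croot and Hart \cite{CH} obtained an exponent of order $\log h$; see also Li \cite{Li}. Bush and Croot went further.

\begin{theorem}[\cite{BushCroot}]\label{bc}
There is an absolute $c>0$ for which each $h$ admits an $\epsilon(h)>0$ such that all large $A\subseteq\mathbb{R}$ with $|A.A|\le|A|^{1+\epsilon(h)}$ satisfy $|hA|\ge|A|^{c\exp(\sqrt{\log h}/10)}$.
\end{theorem}

Mudgal \cite{Mudgal} showed that the exponent $h-o(1)$ would follow from the weak polynomial Freiman--Ruzsa conjecture, which Gowers, Green, Manners and Tao \cite{GGMT} then proved. The outcome is recorded and generalized by Harrison, Mudgal and Schmidt.

\begin{theorem}[\cite{Mudgal,GGMT,HMS}]\label{hms}
If $A\subseteq\mathbb{C}\setminus\{0\}$ and $|A.A|\le K|A|$, then $|hA|\gg_h|A|^hK^{-O_h(1)}$.
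\end{theorem}

This settles the exponent when $h$ is fixed and $\epsilon\to0$, and in that regime it is stronger than Theorem \ref{main}. All these results, however, need $\epsilon$ to shrink as $h$ grows. For a fixed $\epsilon$ they give a bounded exponent, however many summands are used. To our knowledge, unbounded growth was not known for any fixed $\epsilon>0$, even in $\mathbb{Z}$. Theorem \ref{main} replaces the $\epsilon(h)$ of Theorem \ref{bc} by an arbitrary $\epsilon<1$, and Theorem \ref{sharp} shows that the slower growth of the exponent is then unavoidable.

The proof does not use a Freiman-type theorem or the Subspace Theorem. After moving $A$ into a number field, we show that the coincidences among products are governed by the valuations at primes of size at least about $\log h$ and not too much larger. We arrange these valuations in a tree. Each branching of the tree multiplies $|hA|$ by about $\log h$, so there is little branching, and a sharp sumset inequality for trees finishes the argument.

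Several ingredients have precedents. Valuation trees were combined with Chang's inequality and a discrete Pr\'ekopa--Leindler inequality in \cite{ZP}; see also \cite{GMRSZ}. Making coordinates nearly independent by revealing a few of them is known as correlation rounding \cite{BRS}. Our first example adapts one of Erd\H{o}s and Szemer\'edi \cite{ES}, which is applied to $h$-fold sums in \cite{ZP}. The second uses class field towers as in \cite{BSSZ}, with many split primes as in the disproof of the unit distance conjecture \cite{Remarks}.

\subsection{Layout and Notation}
Section 2 collects general lemmas. Section 3 shows that only primes of intermediate size matter, and Section 4 builds the tree. The three theorems are proved in Section 5.

Logarithms are natural, and from now on implied constants are absolute. A \emph{character} is an additive homomorphism to $\mathbb{R}/\mathbb{Z}$. We write $\|\cdot\|$ for the distance to the nearest integer, $\{\cdot\}$ for the fractional part, and $\Ent$ for Shannon entropy. A \emph{random pair} from a partition of a finite set $P$ is a pair $(X,X')$ in which $X$ is uniform on $P$ and $X'$ is uniform on the cell of $X$. We often use that $|jS|\le|hS|$ for $1\le j\le h$.

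\section{Lemmas and Known Results}
Let $F$ be a number field. For each place $v$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and put $n_v:=[F_v:\mathbb{Q}_v]/[F:\mathbb{Q}]$. The weights $n_v$ of the places above any one place of $\mathbb{Q}$ add up to $1$. For finite $v$, we write $v(x)\in\mathbb{Z}\cup\{\infty\}$ for the valuation. The height $\hgt(x):=\sum_vn_v\log^+|x|_v$ satisfies
\[ \hgt(1/x)=\hgt(x),\quad \hgt(xy)\le\hgt(x)+\hgt(y),\quad \hgt(x_1+\dots+x_j)\le\log j+\sum_i\hgt(x_i). \]
If $x$ is a root of a nonzero polynomial with coefficients $c_i$, then
\begin{equation}\label{root}
\hgt(x)\le\log2+\sum_i\hgt(c_i).
\end{equation}
See \cite[Chapter 1]{BG}. Distances and diameters in $F^\times$ refer to the pseudometric
\[ \dist(x,y):=\hgt(x/y)=\tfrac12\sum_vn_v\bigl|\log|x|_v-\log|y|_v\bigr|. \]

\begin{lemma}\label{smallheight}
Let $k\in\mathbb{N}$, $\rho\ge1$ and $\log h\ge5k^2\rho$. If $S\subseteq F^\times$ is finite and has diameter at most $\rho$, then $|S|^k\le|hS|$.
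\end{lemma}
\begin{proof}
Dilate so that $1\in S$, and let $u:=\lceil e^{k(2\rho+2)}\rceil$. The sums $\sum_{i=0}^{k-1}u^ix_i$ with $x_i\in S$ are distinct, since otherwise \eqref{root} gives $\log u\le\log2+k(2\rho+\log2)$. They all lie in $jS$, where $j=\sum_{i<k}u^i\le u^k\le h$.
\end{proof}

The next lemma is Chang's argument \cite[Proposition 6]{Chang}, carried out in a number field.

\begin{lemma}\label{chang}
Let $A\subseteq F^\times$ be finite, let $v_1,\dots,v_j$ be finite places, and let $L\ge2$ be an integer. Then $(v_1(x),\dots,v_j(x))$ takes at most $(2L^2)^j|LA|^{1/L}$ values on $A$.
\end{lemma}
\begin{proof}
For finite $S\subseteq F^\times$, let $f_S$ be the Fourier transform of $1_S$ on the compact dual of the discrete group $F$. Then $\|f_S\|_{2L}^{2L}$ counts the solutions of $x_1+\dots+x_L=x_{L+1}+\dots+x_{2L}$ in $S$. Fix a finite place $v$ and put $S_t:=\{x\in S:v(x)=t\}$. In every solution two variables have the same valuation, so by H\"older's inequality
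\[ \|f_S\|_{2L}^{2L}\le2L^2\sum_t\int|f_{S_t}|^2|f_S|^{2L-2}\le2L^2\|f_S\|_{2L}^{2L-2}\sum_t\|f_{S_t}\|_{2L}^2. \]
Now let $S\subseteq A$ contain one element for each value of the vector. Applying this inequality at $v_1,\dots,v_j$ in turn gives $\|f_S\|_{2L}^2\le(2L^2)^j|S|$. Finally, $|S|^{2L}\le|LS|\,\|f_S\|_{2L}^{2L}$ by Cauchy--Schwarz.
\end{proof}

The following lemma produces sums in both of the next two sections.

\begin{lemma}\label{spread}
Let $D\ge2$ and $n\ge1$ be integers, let $P$ be a finite nonempty subset of an abelian group, and let $\chi_1,\dots,\chi_s$ be characters. Put $a_j(x):=\lfloor nD\{\chi_j(x)\}\rfloor$. Suppose that for each $j$ there is a partition $\mathcal{W}_j$ of $P$, with $a_1,\dots,a_{j-1}$ constant on its cells, whose random pair satisfies
\[ \E\|q\chi_j(X-X')\|^2\ge\frac{\log D}{n}\qquad(q=1,\dots,D). \]
Then $(\chi_1,\dots,\chi_s)$ takes at least $(D/20)^s$ values on $nP$.
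\end{lemma}
\begin{proof}
Let $X_1,\dots,X_n$ be independent and uniform on $P$, and let $Y$ be their sum. Put $b_j:=\lfloor\frac1n\sum_ia_j(X_i)\rfloor\bmod D$. Then $\chi_j(Y)$ lies in the arc $[b_j/D,(b_j+2)/D)$. Each value of $(\chi_j(Y))_j$ is therefore compatible with at most $2^s$ values of $(b_j)_j$, and it suffices to show that $\Ent(b_1,\dots,b_s)\ge s\log(D/10)$.

Fix $j$, and let $\mathcal{F}$ record the cells of $\mathcal{W}_j$ containing $X_1,\dots,X_n$. It determines $b_1,\dots,b_{j-1}$. The Fej\'er kernel $\sum_{|q|<D}(1-|q|/D)e^{2\pi iq\theta}$ is nonnegative, and is at least $4D/\pi^2$ when $\|\theta\|\le1/(2D)$. Hence
\[ \max_b\PP(b_j=b\mid\mathcal{F})\le\frac5D\sum_{|q|<D}\bigl|\E(e^{2\pi iq\chi_j(Y)}\mid\mathcal{F})\bigr|. \]
Each term is a product of $n$ independent, identically distributed factors. By Cauchy--Schwarz and the inequality $\cos2\pi\theta\le1-8\|\theta\|^2$, a term with $q\ne0$ has mean at most
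\[ \bigl(\E\cos2\pi q\chi_j(X-X')\bigr)^{n/2}\le D^{-4}. \]
So $\E\max_b\PP(b_j=b\mid\mathcal{F})\le10/D$. Jensen's inequality now gives
\[ \Ent(b_j\mid b_1,\dots,b_{j-1})\ge\Ent(b_j\mid\mathcal{F})\ge\log(D/10).\qedhere \]
\end{proof}

For a finite set $Z\subseteq\mathbb{Z}^r$ and $z\in Z$, define the \emph{cost}
\[ c_Z(z):=\sum_{i=1}^r\bigl|\{y_i:\ y\in Z,\ y_1=z_1,\dots,y_{i-1}=z_{i-1},\ y_i<z_i\}\bigr|. \]
In the tree of initial segments of $Z$, it counts the branches that leave the path to $z$ on the left.

\begin{lemma}\label{tree}
Suppose that $0<\alpha\le1$, $w\ge1$ and
\begin{equation}\label{aw}
a^{2\alpha}+w(1-a)^\alpha\ge1\qquad(0\le a\le1).
\end{equation}
Then any positive functions $f,f'$ on finite nonempty sets $Z,Z'\subseteq\mathbb{Z}^r$ satisfy
\[ \sum_{s\in Z+Z'}\ \max_{z+z'=s}w^{c_Z(z)+c_{Z'}(z')}f(z)^\alpha f'(z')^\alpha\ge\Bigl(\sum f\Bigr)^\alpha\Bigl(\sum f'\Bigr)^\alpha. \]
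\end{lemma}
\begin{proof}
For $r=1$ we induct on $|Z|+|Z'|$. Normalize so that $\sum f=\sum f'=1$. By symmetry, assume that $a:=f(\min Z)\le f'(\min Z')$. The smallest $s$ contributes at least $a^{2\alpha}$, which suffices if $a=1$. Otherwise, delete $\min Z$ from $Z$. This lowers the cost of each remaining element by $1$, and the remaining sums all exceed the smallest one. By induction they contribute at least $w(1-a)^\alpha$, and \eqref{aw} applies.

For $r>1$, apply the case $r=1$ to the marginals of $f$ and $f'$ on the first coordinate. For each value of $s_1$, choose a maximizing pair $(z_1,z_1')$ and apply the case $r-1$ to the fibers above $z_1$ and $z_1'$.
\end{proof}

\begin{lemma}\label{calculus}
The ratio $g(2\lambda)/g(\lambda)$ decreases strictly from $2$ to $1$ on $(0,\infty)$. Moreover, the numbers
\[ \alpha:=\frac{\log(1+2\lambda)}{2\log(1+\lambda)},\qquad w:=\frac{2\lambda}{1+2\lambda}\Bigl(\frac{1+\lambda}{\lambda}\Bigr)^\alpha \]
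satisfy the hypotheses of Lemma \ref{tree}, as well as
\begin{equation}\label{legendre}
2\alpha g(\lambda)-g(2\lambda)=2\lambda\log w,\qquad\log w\gg(1+\lambda)^{-2}.
\end{equation}
If $g(2\lambda)=(1+\epsilon)g(\lambda)$, then $1+\lambda\le2^{1/\epsilon}$.
\end{lemma}
\begin{proof}
We have $g'=\log(1+1/\lambda)$ and $g=\log(1+\lambda)+\lambda g'$. Thus $\lambda g'/g=1/(1+u)$ with $u:=\log(1+\lambda)/(\lambda g')$, and
\[ \frac{\lambda u'}{u}=\frac{\lambda}{(1+\lambda)\log(1+\lambda)}+\frac1{(1+\lambda)\log(1+1/\lambda)}-1>0 \]
because $\log(1+x)<x$. So $\log g$ is strictly concave in $\log\lambda$, and the ratio decreases. Its limits, and also \eqref{ends}, follow from the expansions $g=\lambda-\lambda\log\lambda+O(\lambda^2)$ at $0$ and $g=\log\lambda+1+O(1/\lambda)$ at $\infty$.

Clearly $1/2<\alpha<1$. The derivative of $(1-a^{2\alpha})/(1-a)^\alpha$ on $(0,1)$ has the sign of $1+a^{2\alpha}-2a^{2\alpha-1}$. This expression equals $1$ at $a=0$, decreases, and then increases to $0$ at $a=1$. Its only zero in $(0,1)$ is $a=1/(1+\lambda)$, where $a^{2\alpha}=1/(1+2\lambda)$. The maximum of the quotient is therefore $w$, which gives \eqref{aw} and $w>1$.

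The identity in \eqref{legendre} follows by substitution. The lower bound follows by continuity, since $w\to2$ at $0$ and $\log w\sim(\log2)/(2\lambda\log\lambda)$ at $\infty$. Finally, $\lambda g'\le1$ gives $\epsilon\log(1+\lambda)\le g(2\lambda)-g(\lambda)\le\log2$.
\end{proof}

For Theorem \ref{sharp} we quote the Golod--Shafarevich criterion with prescribed splitting.

\begin{theorem}[see \cite{Maire,TV}]\label{gs}
Let $\Sigma$ be a finite set of places of a number field $F_0$ that contains the infinite places. Suppose that $F_0$ has an unramified extension with Galois group $(\mathbb{Z}/2\mathbb{Z})^r$ in which $\Sigma$ splits completely, where $r\ge2+2\sqrt{|\Sigma|+1}$. Then $F_0$ has unramified extensions of arbitrarily large degree in which $\Sigma$ splits completely.
\end{theorem}

\section{Sets Whose Reciprocals Also Have Few Sums}
In this section and the next, $h$ is larger than an absolute constant, $H\ge\log h$ is a real number, and $L$ is an integer with
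\begin{equation}\label{Lrange}
\log\log h\le L\le(\log h)^{1/20}.
\end{equation}
In particular, $L$ is large and $H\ge L^{20}$. Set
\[ k:=L^3,\qquad R:=2^{k^2},\qquad T:=R^2,\qquad T_0:=\Bigl\lfloor\frac{\log h}{L^{13}}\Bigr\rfloor,\qquad\rho_0:=\frac{\log h}{5k^2}. \]
A place of $F$ is \emph{intermediate} if it lies above a prime $p$ with $T_0<p\le T$. Such places exist, and their total weight is at most $T$. Two elements $x,y\in F^\times$ are \emph{close} if the intermediate places with $v(x)\ne v(y)$ have total weight at most $1$.

A finite set $S\subseteq F^\times$ is \emph{admissible} if its elements are pairwise close and both $|hS|$ and $|hS^{-1}|$ are at most $e^H$, where $S^{-1}:=\{1/x:x\in S\}$. Subsets and dilates of admissible sets are admissible. With $\gamma(x):=(x,1/x)$, an admissible set satisfies $|j\gamma(S)|\le e^{2H}$ for all $j\le h$.

\begin{proposition}\label{divisor}
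Every nonempty admissible set $S$ satisfies $\log|S|\ll H/L$.
\end{proposition}

The main work lies in the case where all distances are comparable.

\begin{lemma}\label{onescale}
Let $\rho\ge\rho_0/4$. If $S$ is admissible and $\rho<\dist(x,y)\le4\rho$ for all distinct $x,y\in S$, then $|S|\le e^{10H/k}$.
\end{lemma}

We begin by confining the relevant comparisons to a set of bounded measure. A \emph{threshold} is a pair $(v,t)$ with $v$ a place and $t\in\mathbb{R}$. Let $\mu$ be the measure on thresholds that equals $n_v\,dt$ above each $v$. Let $I(x,y)$ be the set of thresholds with $t$ strictly between $\log|x|_v$ and $\log|y|_v$, so that $\mu(I(x,y))=2\dist(x,y)$.

\begin{lemma}\label{box}
Let $S$ be as in Lemma \ref{onescale}, with $1\in S$. There are a subset $S'$ with $|S'|\ge e^{-3H/k}|S|$ and a set $U$ of thresholds with $\mu(U)\le10k\rho$ such that $\mu(I(x,y)\cap U)\ge3\rho/2$ for all distinct $x,y\in S'$.
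\end{lemma}
\begin{proof}
For $z\in F$, let $U^\pm(z):=\{(v,t):0<\pm t<\log|z|_v\}$. Both sets have measure $\hgt(z)$, and $I(1,x)=U^+(x)\cup U^-(1/x)$. Put $M:=64k$. Given $x_1,\dots,x_k\in S$, choose $c_1,\dots,c_k$ independently and uniformly from $\{1,\dots,M\}$, and set
\[ (s,s'):=\sum_ic_i\gamma(x_i),\qquad U:=U^+(s)\cup U^-(s'). \]
Then $\mu(U)\le2k(4\rho+\log M)+2\log k\le10k\rho$.

Fix $i$ and $v$, and condition on the other coefficients, so that $s=x_i(c_i-z)$ with $z$ fixed. Unless $c_i$ takes one value, chosen $v$-adically nearest to $z$, the triangle inequality gives $|c_i-z|_v\ge1/M$. It even gives $|c_i-z|_v\ge1$ when $v$ lies above a prime greater than $M$. The other places have total weight at most $M$. Summing over $v$, we obtain
\[ \E\,\mu\bigl(U^+(x_i)\setminus U^+(s)\bigr)\le\hgt(x_i)/M+M\log M, \]
and the same bound holds for $U^-(1/x_i)\setminus U^-(s')$. As $\rho\ge L^{14}/20$, some choice of coefficients gives
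\[ \sum_i\mu\bigl(I(1,x_i)\setminus U\bigr)\le2k(4\rho/M+M\log M)\le\rho/4. \]

Make such a choice for every tuple. There are at most $kMe^{2H}\le e^{3H}$ possible pairs $(s,s')$, so at least $e^{-3H}|S|^k$ tuples share one pair, and hence one $U$. Let $S'$ consist of the entries of these tuples. It has the stated size. Since $I(x,y)\subseteq I(1,x)\cup I(1,y)$ up to a null set, we have $\mu(I(x,y)\cap U)\ge2\rho-\rho/2$ for distinct $x,y\in S'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{onescale}]
Dilate so that $1\in S$, and take $S'$ and $U$ from Lemma \ref{box}. We may assume that $|S'|\ge2$. Put $P:=\gamma(S')$.

Call a place \emph{small} if it is infinite or lies above a prime $p\le T$. Say that $(v,t)$ \emph{separates} $x$ and $y$ if it belongs to $I(x,y)$ and, when $v$ is small, $t$ is at least $6\log R$ away from both $\log|x|_v$ and $\log|y|_v$. For $x,y\in S'$, closeness shows that the small places with $|x|_v\ne|y|_v$ have weight at most $T_0+1$. The extra condition therefore removes measure at most $12(T_0+1)\log R\le\rho/2$. It follows that a random threshold from $U$ separates any two given distinct elements of $S'$ with probability at least $1/(10k)$.

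\medskip\noindent\textbf{Characters.}
Call $\theta\in\mathbb{R}/\mathbb{Z}$ \emph{generic} if $\|q\theta\|\ge1/(100R)$ for $q=1,\dots,R$. To each threshold we attach a random character $\psi_{v,t}$ of $F$ with two properties.
\begin{enumerate}
\item If $|z|_v\le e^t$, then $\|\psi_{v,t}(z)\|\le R^{-5}$.
\item If $|z|_v>e^t$, and also $|z|_v\ge R^6e^t/2$ when $v$ is small, then $\psi_{v,t}(z)$ is generic with probability at least $1/2$.
\end{enumerate}
For finite $v$, take a Haar random character of the discrete group $F/\{z:|z|_v\le e^t\}$. In the second property, $qz$ has order at least $R^2$ in this group for each $q\le R$. Hence $\|q\psi_{v,t}(z)\|<1/(100R)$ has probability at most $1/(50R)+R^{-2}$, and a union bound applies.

For infinite $v$, given by an embedding $\sigma$, take $\psi_{v,t}(z):=\xi_1\operatorname{Re}\sigma z+\xi_2\operatorname{Im}\sigma z$ with $\xi_1,\xi_2$ independent and uniform on $[0,e^{-t}R^{-5}/2]$. In the second property, one of the two terms is uniform on an interval of length at least $1$. So $q\psi_{v,t}(z)$ has density at most $2$ modulo $1$, and a union bound applies again.

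We claim the following. If $P'\subseteq P$, and $X,X'$ are random elements of $P$ with $\PP(X\ne X')\ge1/2$, then some character $\chi$ of $F^2$ satisfies
\begin{equation}\label{claim}
\|\chi\|\le R^{-5}\text{ on at least half of }P',\qquad\PP\bigl(\chi(X-X')\text{ is generic}\bigr)\ge\frac1{40k}.
\end{equation}
To see this, choose $(v,t)$ at random from $U$. If $|x|_v\le e^t$ for at least half of the points $\gamma(x)\in P'$, let $\chi$ be $\psi_{v,t}$ applied to the first coordinate. Otherwise let it be $\psi_{v,-t}$ applied to the second. The first condition then holds. If $(v,t)$ separates $x$ and $y$, the second property applies both to $x-y$ at $(v,t)$ and to $1/x-1/y$ at $(v,-t)$. So the second condition holds on average, and the claim follows.

Starting from $P_0:=P$, we perform the following for $i=1,\dots,k$.

\medskip\noindent\textbf{Step $i$.}
We choose characters $\chi_1,\chi_2,\dots$ in succession, and put $a_j:=\lfloor R^4\{\chi_j\}\rfloor$. Let $\mathcal{W}_j$ be the partition of $P_{i-1}$ by the values of $a_1,\dots,a_{j-1}$. Stop if it has more than $|P_{i-1}|/2$ cells. Otherwise its random pair is distinct with probability at least $1/2$. Choose $\chi_j$ by \eqref{claim}, taking for $P'$ the part of $P_{i-1}$ on which all the earlier characters have norm at most $R^{-5}$.

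Since $1/(40k(100R)^2)\ge(\log R)/R^3$, Lemma \ref{spread} applies with $D=R$ and $n=R^3\le h$. It gives $(R/20)^j\le e^{2H}$, so we stop after choosing $s\le4H/k^2$ characters. Let $P_i\subseteq P_{i-1}$ be the set on which all of them have norm at most $R^{-5}$. Then $|P_i|\ge2^{-s}|P_{i-1}|$.

Pick one point from each cell of the final partition, and keep those with the most common parity pattern of $(a_1,\dots,a_s)$. This gives $C_i\subseteq P_{i-1}$ with $|C_i|\ge2^{-s-1}|P_{i-1}|$. As $R^4$ is even, any distinct $u,u'\in C_i$ have $\|\chi_j(u-u')\|\ge R^{-4}$ for some $j$.

\medskip\noindent\textbf{Analysis.}
The sums $u_1+\dots+u_k$ with $u_i\in C_i$ are distinct. Indeed, suppose two tuples first differ at $i$. Some character from Step $i$ has norm at least $R^{-4}$ on the difference of the $i$th terms. The later terms lie in $P_i$ and contribute at most $2kR^{-5}<R^{-4}$. Thus $\prod_i|C_i|\le e^{2H}$, while $|C_i|\ge2^{-4H/k-1}|P|$ for each $i$. Hence $\log|P|\le7H/k$, and so $\log|S|\le10H/k$.
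\end{proof}

\begin{proof}[Proof of Proposition \ref{divisor}]
Put $N:=e^{10H/k}$. We first show that any nonempty $S'\subseteq S$, of diameter $\Delta$ say, has a subset of size at least $|S'|/N$ and diameter at most $\Delta/2$. If $\Delta\le\rho_0$, then $|S'|\le N$ by Lemma \ref{smallheight}, and a single point will do. Otherwise, a maximal subset with mutual distances greater than $\Delta/4$ has at most $N$ points by Lemma \ref{onescale}. The balls of radius $\Delta/4$ about these points cover $S'$, and we take the most populous.

Let $S_0:=S$. For $i=1,\dots,L$, let $\Delta_i$ be the least diameter of a subset containing more than half of $S_{i-1}$. Halving the diameter of such a subset $O(\log L)$ times, we obtain $S_i\subseteq S_{i-1}$ of diameter at most $r_i:=\Delta_i/(30L)$, with $|S_i|\ge N^{-O(\log L)}|S_{i-1}|$. The total loss is $N^{O(L\log L)}=e^{O(H/L)}$, so it suffices to bound $|S_L|$. By Lemma \ref{smallheight}, we may assume that its diameter exceeds $\rho_0$. Then every $r_i\ge1$. Dilate so that $1\in S_L$.

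Let $C_i:=\{x\in S_{i-1}:\hgt(x)\ge\Delta_i/2\}$. The rest of $S_{i-1}$ has diameter less than $\Delta_i$, so $|C_i|\ge|S_{i-1}|/2\ge|S_L|/2$. We claim that the sums $\gamma(x_1)+\dots+\gamma(x_L)$ with $x_i\in C_i$ are distinct. Suppose that tuples $(x_j)$ and $(y_j)$ have the same sum and first differ at $i$. Then the nonzero numbers
\[ s:=x_i-y_i,\qquad s':=1/x_i-1/y_i \]
are signed sums of at most $2L$ elements of $S_i\cup S_i^{-1}$. Each therefore has height at most $4Lr_i$. But $x_i^2-sx_i+s/s'=0$, so \eqref{root} gives $\hgt(x_i)\le13Lr_i<\Delta_i/2$, a contradiction. Hence $(|S_L|/2)^L\le e^{2H}$, as required.
\end{proof}

\section{Finding a Valuation Tree of Small Cost}
We keep the parameters of Section 3. The next proposition is the source of the factor $\log\log h$.

\begin{proposition}\label{cheap}
Let $A\subseteq F^\times$ be finite and nonempty, with $|hA|\le e^H$. There are a subset $A^*$ with $|A^*|\ge e^{-O(H/L)}|A|$ and a homomorphism $\phi:F^\times\to\mathbb{Z}^r$ such that:
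\begin{enumerate}
\item elements of $A^*$ with the same image under $\phi$ are close;
\item with $Z:=\phi(A^*)$, every $z\in Z$ has $c_Z(z)\le H/\log(T_0/20)$.
\end{enumerate}
\end{proposition}

The map $\phi$ will list the valuations at randomly chosen intermediate places. These places may far outnumber the $h$ summands available, so we treat them in batches, each batch using its own summands. For this to work, the places in a batch must behave almost independently.

\begin{proof}
Set
\[ B:=T^L,\qquad n:=B^3,\qquad\ell:=\lceil3TH/B^8\rceil,\qquad M:=\lceil3TH/\ell\rceil,\qquad m:=M\ell. \]
Then $3TH\le m\le6TH$ and $nM\le B^{11}\le h$. Choose intermediate places $v_1,\dots,v_m$ independently, with probabilities proportional to $n_v$. Split the indices into $M$ consecutive batches of length $\ell$. Two elements that are not close agree at all these places with probability at most $e^{-m/T}\le e^{-3H}$. As $|A|\le e^H$, with probability at least $1-e^{-H}$ we have:
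\begin{equation}\label{agree}
\text{if $x,y\in A$ and $v_j(x)=v_j(y)$ for all $j$, then $x$ and $y$ are close.}
\end{equation}

\noindent\textbf{The partitions.}
For a nonempty $K\subseteq A$ and an intermediate place $v$, call $t$ \emph{popular} if $v(x)=t$ for at least $|K|/B$ elements of $K$. For each popular $t$, fix a character $\chi_{K,v,t}$ of $F$ that vanishes on $\{z:v(z)>t\}$ and is nonzero on at least half of $\{x\in K:v(x)=t\}$. A Haar random character of the quotient shows that one exists. The \emph{digits} of $x\in K$ at $v$ are the integers $\lfloor nT_0\{\chi_{K,v,t}(x)\}\rfloor$, listed by increasing $t$ and padded with zeros to length $B$.

Let $X$ be uniform on $A$ and independent of the places. For a partition $\cP$ of $A$, let $\pi_v(\cP)$ be the random vector $(\PP(v(X)=t\mid\cP))_{t\in\mathbb{Z}}$. Put
\[ \Phi(\cP):=\E\|\pi_v(\cP)\|_2^2\in[0,1], \]
where we average over $X$ and over a fresh random place $v$. If $\cP'$ refines $\cP$, orthogonality gives
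\begin{equation}\label{pyth}
\Phi(\cP')-\Phi(\cP)=\E\|\pi_v(\cP')-\pi_v(\cP)\|_2^2.
\end{equation}

We define partitions $\cP_0=\{A\},\cP_1,\dots,\cP_M$, where $\cP_b$ depends only on the places in the first $b$ batches. In batch $b$, the digits of an element are taken relative to its cell in $\cP_{b-1}$. For $j$ in batch $b$, let $\cQ_j$ be the refinement of $\cP_{b-1}$ by the valuations and digits at the earlier places of that batch. Call the batch \emph{bad} if, for some $j$ in it,
\[ \E\,\Phi(\cQ_j)-\E\,\Phi(\cP_{b-1})>B^{-6}, \]
and \emph{good} otherwise. These expectations are over the places, so being bad is a deterministic property of $b$. To obtain $\cP_b$, refine $\cP_{b-1}$ by the valuations at all places of the batch, and also by the digits if the batch is bad.

Each bad batch raises $\E\,\Phi$ by more than $B^{-6}$, so there are at most $B^6$ of them. If $\ell=1$ there are none, and if $\ell>1$ then $\ell\le2m/B^8$. Thus at most $2m/B^2$ indices lie in bad batches. For $j$ in a good batch $b$, the place $v_j$ is independent of $\cQ_j$ and $\cP_{b-1}$. So \eqref{pyth} gives
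\begin{equation}\label{stable}
\E\,\delta_j\le B^{-6},\qquad\text{where }\delta_j:=\|\pi_{v_j}(\cQ_j)-\pi_{v_j}(\cP_{b-1})\|_2^2.
\end{equation}

\noindent\textbf{Exceptional indices.}
Given the places, let $x\in A$, let $j$ lie in batch $b$, and let $K$ be the cell of $x$ in $\cP_{b-1}$. Call $j$ \emph{regular} for $x$ if the batch is good, the average of $\delta_j$ over $K$ is at most $1/(16B^4)$, and $v_j(x)$ is popular in $K$. Let $J(x)$ be the set of indices that are not regular for $x$.

We bound $\E|J(X)|$. In a good batch, the second condition fails with probability at most $16/B^2$ by \eqref{stable}. For the third, let $\beta_j$ and $\beta_j'$ be the entries of $\pi_{v_j}(\cP_{b-1})$ and $\pi_{v_j}(\cQ_j)$ at $t=v_j(X)$. If $\beta<1/B$ and $\beta'>2/B$, then $\beta'\le2B(\beta'-\beta)^2$. Summing over $t$ yields
\[ \PP(\beta_j<1/B,\ \beta_j'>2/B)\le2B\,\E\,\delta_j\le2B^{-5}. \]
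Also, $v_1,\dots,v_{j-1}$ are constant on the cells of $\cQ_j$. For any fixed places, the chain rule therefore gives
\[ \sum_j\E\log(1/\beta_j')=\sum_j\Ent(v_j(X)\mid\cQ_j)\le\log|A|\le H. \]
So the expected number of $j$ with $\beta_j'\le2/B$ is at most $H/\log(B/2)$. Altogether,
\[ \E|J(X)|\le\frac{20m}{B^2}+\frac{H}{\log(B/2)}\le\frac{2H}{\log B}. \]
By two applications of Markov's inequality, we can fix the places so that \eqref{agree} holds and at least half of the elements of $A$ have $|J(x)|\le J_0:=8H/\log B$.

\medskip\noindent\textbf{Producing sums.}
Fix $x\in A$, and let $K_b$ be its cell in $\cP_{b-1}$. List the characters $\chi_{K_b,v_j,t}$ for which $j$ is in batch $b$ and regular for $x$, and $t<v_j(x)$ is popular in $K_b$. Order them by $j$ and then by increasing $t$, and let $s_b$ be their number. We show that
\begin{equation}\label{gain}
s_1+\dots+s_M\le H/\log(T_0/20).
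\end{equation}

We check the hypothesis of Lemma \ref{spread} with $P=K_b$ and $D=T_0$. Probabilities now refer to the uniform measure on $K_b$. For $\chi=\chi_{K_b,v_j,t}$ in the list, let $\mathcal{W}$ be the restriction of $\cQ_j$ to $K_b$, refined by the digits at $v_j$ that belong to popular values less than $t$. Put
\[ E_1:=\{y\in K_b:v_j(y)=t,\ \chi(y)\ne0\},\qquad E_2:=\{y\in K_b:v_j(y)=v_j(x)\}. \]
Then $\PP(E_1)\ge1/(2B)$ and $\PP(E_2)\ge1/B$. The extra digits all vanish on $E_1\cup E_2$. So within each cell of $\cQ_j$, the set $E_1\cup E_2$ lies in a single cell of $\mathcal{W}$. A random pair $(Y,Y')$ from $\mathcal{W}$ therefore satisfies
\begin{align*}
\PP(Y\in E_1,\ Y'\in E_2)&\ge\E\bigl[\PP(E_1\mid\cQ_j)\,\PP(E_2\mid\cQ_j)\bigr]\\
&\ge\PP(E_1)\PP(E_2)-\E\bigl|\PP(E_2\mid\cQ_j)-\PP(E_2)\bigr|\ge\frac1{4B^2},
\end{align*}
where the last step uses the regularity of $j$. On this event $\chi(Y-Y')=\chi(Y)$ has order exactly $p$, the prime below $v_j$, because $v_j(pY)>t$. Since $T_0<p\le T$, for $1\le q\le T_0$ we get
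\[ \E\|q\chi(Y-Y')\|^2\ge\frac1{4B^2T^2}\ge\frac{\log T_0}{n}. \]

Lemma \ref{spread} now provides $C_b\subseteq nK_b$, of size at least $(T_0/20)^{s_b}$, whose points are distinguished by the characters listed for batch $b$. These characters vanish on $K_{b'}$ for every $b'>b$, since $v_j=v_j(x)>t$ there. By considering the first index at which two tuples differ, we see that the sums in $C_1+\dots+C_M$ are distinct. They lie in $(nM)A$, which proves \eqref{gain}.

\medskip\noindent\textbf{Choosing $A^*$.}
Among the elements with $|J(x)|\le J_0$, we pass to a largest subset $A^*$ on which three things are constant.
\begin{itemize}
\item The set $J=J(x)$. There are at most $(em/J_0)^{J_0}\le T^{2J_0}=e^{16H/L}$ possibilities.
\item The valuations $v_j(x)$ for $j\in J$. Given $J$, there are at most $(2L^2)^{J_0}e^{H/L}$ possibilities by Lemma \ref{chang}.
\item The digits in the bad batches. There are at most $(nT_0)^{2m/B}\le e^{H/L}$ possibilities.
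\end{itemize}
Thus $|A^*|\ge e^{-O(H/L)}|A|$. Put $\phi(x):=(v_j(x))_{j\notin J}$, with the indices in increasing order. The first conclusion follows from \eqref{agree}.

For the second, let $j\notin J$ lie in batch $b$, and suppose that the coordinates of $\phi$ before $j$ agree on $x,y\in A^*$. Then $x$ and $y$ have the same valuations at all indices before $j$, and the same digits in the bad batches. By induction on the batches, they lie in the same cell of $\cP_{b-1}$. As $j$ is regular for $y$, the value $v_j(y)$ is popular in that cell. Hence $c_Z(\phi(x))\le s_1+\dots+s_M$, and \eqref{gain} completes the proof.
\end{proof}

\section{Proof of Main Theorem}
Both lower bounds come from one inequality.

\begin{proposition}\label{mainprop}
Let $h$ be sufficiently large, let the integer $L$ satisfy \eqref{Lrange}, and put $\Lambda:=\log\log h-14\log L$. Let $\alpha$ and $w$ be as in Lemma \ref{tree}. Then every finite nonempty $A\subseteq\mathbb{C}$ satisfies
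\[ \log|A.A|\ge2\alpha\log|A|-\Bigl(\frac{2\log w}{\Lambda}+O\Bigl(\frac1L\Bigr)\Bigr)\log|hA|. \]
\end{proposition}
\begin{proof}
We may assume that $|A|\ge2$, so that $H:=\log|hA|\ge\log h$. Keeping this value of $H$, delete $0$ from $A$. This changes $\log|A|$ by at most $\log2\le H/L$. Consider the $\mathbb{Q}$-algebra generated by $A$ and the inverses of the nonzero differences of elements of $A\cup\{0\}$. Its quotient by a maximal ideal is a number field $F$. The set $A$ maps injectively into $F^\times$, and neither $|A.A|$ nor $|hA|$ increases. So we may assume that $A\subseteq F^\times$.

Take $A^*$, $\phi$ and $Z$ from Proposition \ref{cheap}, and let $A_z:=\{x\in A^*:\phi(x)=z\}$. For $z,z'\in Z$ and $y\in F^\times$, the set $\{x\in A_z:y/x\in A_{z'}\}$ is admissible. Proposition \ref{divisor} therefore gives
\[ |A_z.A_{z'}|\ge e^{-O(H/L)}|A_z||A_{z'}|\ge e^{-O(H/L)}|A_z|^\alpha|A_{z'}|^\alpha. \]
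Product sets with different values of $z+z'$ are disjoint. Since $\log(T_0/20)\ge\Lambda>0$, every cost is at most $H/\Lambda$. Lemma \ref{tree}, with $f(z)=f'(z)=|A_z|$, now yields
\[ |A.A|\ge\sum_{s\in Z+Z}\max_{z+z'=s}|A_z.A_{z'}|\ge e^{-O(H/L)}\,w^{-2H/\Lambda}\,|A^*|^{2\alpha}. \]
The lower bound for $|A^*|$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\lambda$ correspond to $\epsilon$, take $\alpha$ and $w$ from Lemma \ref{calculus}, and put $L:=\lceil4^{1/\epsilon}(\log\log h)^2\rceil$. If $L>(\log h)^{1/20}$, the exponent in the theorem is negative once $C$ is large, and there is nothing to prove. Otherwise Proposition \ref{mainprop} applies. By Lemma \ref{calculus},
\[ 2\alpha-1-\epsilon=2\kappa(\epsilon)\log w,\qquad\frac1L\ll\frac{\log w}{\Lambda^2}. \]
Inserting $|A.A|\le|A|^{1+\epsilon}$ and dividing by $2\log w$, we get
\[ \kappa(\epsilon)\log|A|\le\bigl(\Lambda^{-1}+O(\Lambda^{-2})\bigr)\log|hA|. \]
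Hence $\log|hA|\ge\kappa(\epsilon)(\Lambda-O(1))\log|A|$. It remains to note that
\[ \Lambda=\log\log h-O(\log\log\log h+1/\epsilon).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{endpoint}]
The pair $\alpha=1$, $w=2$ satisfies \eqref{aw}. Apply Proposition \ref{mainprop} with $L=\lceil(\log\log h)^2\rceil$. By the first part of Theorem \ref{sharp}, proved below, any constant that can replace $\log4$ is at least $(1-\epsilon)/\kappa(\epsilon)$ for every $\epsilon$. This tends to $\log4$ as $\epsilon\to1$, by \eqref{ends}.
\end{proof}

\subsection{The Constructions}
\begin{proof}[Proof of Theorem \ref{sharp}]
Put $t:=\lceil\log h\rceil$. All $o(1)$ terms refer to $h\to\infty$, and are uniform in the degree of the field. For $f=1$ and $f=2$, we need a totally real field $F$ of degree $d$ and discriminant $\Delta^d$ such that
\begin{equation}\label{field}
\log\Delta=o(t),\qquad\text{$F$ has $s:=td/f$ distinct prime ideals of norm at most $t^{f+o(1)}$.}
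\end{equation}
For $f=1$ we take $F=\mathbb{Q}$.

For $f=2$ we find such fields of arbitrarily large degree. Let $r:=\lceil3+2\sqrt{t+3}\rceil$, let $q_1,\dots,q_r$ be the first primes congruent to $1$ modulo $20$, and let $Q$ be their product. A prime congruent to $3$ modulo $10$ is inert in exactly one of $\mathbb{Q}(\sqrt Q)$ and $\mathbb{Q}(\sqrt{5Q})$. So one of these two fields, say $F_0$, has $t$ inert primes of size $O(t\log t)$. Let $\Sigma$ consist of these primes and the two real places.

By genus theory, $F_0(\sqrt{q_1},\dots,\sqrt{q_r})$ is a totally real unramified extension of $F_0$, of degree at least $2^{r-1}$. The inert primes are principal, so they split completely in it. Theorem \ref{gs} now gives totally real unramified extensions $F$ of arbitrarily large degree $d$, in which each of our $t$ rational primes $p$ factors into $d/2$ primes of norm $p^2$. Since $\Delta\le\sqrt{5Q}=\exp(O(\sqrt t\log t))$, they satisfy \eqref{field}.

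Let $\lambda$ correspond to $\epsilon$, and fix $\theta>\lambda$. Then $g(2\theta)<(1+\epsilon)g(\theta)$. Let $\mathcal{I}$ be the set of products of $\lfloor\theta s\rfloor$ of the $s$ prime ideals, with repetition allowed. Stirling's formula gives
\[ \log|\mathcal{I}|=(g(\theta)+o(1))s,\qquad\log|\mathcal{I}.\mathcal{I}|=(g(2\theta)+o(1))s. \]
Write $\mathrm{N}$ for the norm. By Minkowski's theorem, each $I\in\mathcal{I}$ contains a nonzero $x_I$ whose conjugates all have absolute value at most $\mathrm{N}(I)^{1/d}\Delta^{1/2}$. Let $A:=\{x_I:I\in\mathcal{I}\}$, regarded as a real set through one embedding. If $F=\mathbb{Q}$, then $A\subseteq\mathbb{Z}$.

We have $(x_I)=IJ$ with $J$ an integral ideal of norm at most $\Delta^{d/2}$, and the pair $(x_I,J)$ determines $I$. The number of such $J$ is at most $\Delta^d\zeta_F(2)\le(2\Delta)^d=e^{o(s)}$. Therefore $\log|A|=(g(\theta)+o(1))s$.

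Distinct elements of an ideal $I$ differ by at least $\mathrm{N}(I)^{1/d}$ in some embedding. So at most $(2Y+1)^d$ of them have all conjugates bounded by $Y\mathrm{N}(I)^{1/d}$. Applying this to the ideals in $\mathcal{I}.\mathcal{I}$, we find that for large $h$
\[ |A.A|\le|\mathcal{I}.\mathcal{I}|(2\Delta+1)^d=e^{(g(2\theta)+o(1))s}\le|A|^{1+\epsilon}. \]
The conjugates of elements of $hA$ are at most $h\Delta^{1/2}t^{(f+o(1))\theta s/d}=t^{(\theta+o(1))t}$. The same bound, applied to the unit ideal, gives $\log|hA|\le(\theta+o(1))\,dt\log t$. Hence
\[ \frac{\log|hA|}{\log|A|}\le\Bigl(\frac{f\theta}{g(\theta)}+o(1)\Bigr)\log\log h. \]
Taking $\theta$ close enough to $\lambda$ proves both parts, since $|A|\to\infty$ with $d$ when $f=2$.
\end{proof}

The factor $2$ in the second part is the residue degree of the primes in the tower. It would disappear if \eqref{field} could be satisfied with $f=1$ by fields of arbitrarily large degree. We do not know whether such fields exist.

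\end{document}
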